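\documentclass[10pt]{amsart}

\usepackage{amssymb,esint}
\usepackage[colorlinks=true]{hyperref}
\usepackage{geometry}

\newtheorem{lm}{Lemma}[section]
\newtheorem{teo}[lm]{Theorem}
\newtheorem{prop}[lm]{Proposition}
\theoremstyle{definition}
\newtheorem{oss}[lm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}^{s,2}_0}
\newcommand{\e}{\mathfrak{e}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\tu}{\widetilde u}
\newcommand{\dist}{\mathrm{dist}}

\title[Faber-Krahn inequalities of arbitrary order]{Sharp quantitative Faber-Krahn inequalities of arbitrary order\\ for exponents close to one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{49Q10, 35R11, 35J40, 46E35}
\keywords{Higher order fractional Laplacian, Poincar\'e-Sobolev constants, stability, Hardy inequality}

\begin{document}

\begin{abstract}
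For every real $s>1$ and every dimension $N\ge 2$, we prove that balls minimize the Poincar\'e-Sobolev constant of the embedding $\D(\Omega)\hookrightarrow L^q(\Omega)$ among open sets of given measure, for all $q$ in an interval $[1,q_0]$ with $q_0=q_0(N,s)>1$. The deficit controls the square of the Fraenkel asymmetry, and this power is optimal. The proof restricts functions to lines and never symmetrizes them. It does not reach the eigenvalue case $q=2$.
\end{abstract}

\maketitle

\begin{center}
\begin{minipage}{11cm}
\small
\tableofcontents
\end{minipage}
\end{center}

\section{Introduction}

\subsection{The Faber-Krahn inequality}
For $s>0$ and an open set $\Omega\subset\R^N$ of finite measure, let $\D(\Omega)$ be the completion of $C^\infty_0(\Omega)$ for the norm
\[
[u]_s=\left(\int_{\R^N}|\xi|^{2s}\,|\widehat u(\xi)|^2\,d\xi\right)^\frac12 ,
\]
where the Fourier transform is unitary. For a subcritical exponent $q\ge 1$, the {\it Poincar\'e-Sobolev constant} of $\Omega$ is
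\[
\lambda_{s,q}(\Omega)=\inf_{u\in C^\infty_0(\Omega)}\Big\{[u]_s^2\, :\, \|u\|_{L^q(\Omega)}=1\Big\}.
\]
Thus $\lambda_{s,2}$ is the first Dirichlet eigenvalue of $(-\Delta)^s$, while $1/\lambda_{s,1}$ is a torsional rigidity. The {\it Faber-Krahn inequality} for the pair $(s,q)$ is the statement
\begin{equation}\label{FK}
|\Omega|^{\frac2q-1+\frac{2s}N}\,\lambda_{s,q}(\Omega)\ge |B|^{\frac2q-1+\frac{2s}N}\,\lambda_{s,q}(B),
\end{equation}
where $B$ is a ball. When $0<s\le 1$, it is a consequence of the P\'olya-Szeg\H{o} principle.

In this range the stability of \eqref{FK} is also understood. It is measured through the {\it Fraenkel asymmetry}
\[
\mathcal{A}(\Omega)=\inf\left\{\frac{|\Omega\Delta B|}{|\Omega|}\, :\, B \mbox{ ball},\ |B|=|\Omega|\right\}.
\]
For $s=1$, Brasco, De Philippis and Velichkov \cite{BDV} showed that the difference of the two sides controls $\mathcal{A}(\Omega)^2$. Guerra, Machado and Ramos \cite{GMR} obtained a computable constant. For $0<s<1$, Brasco, Cinti and Vita \cite{BCV} proved an estimate with $\mathcal{A}(\Omega)^{3/s}$ and conjectured the power $2$. For the eigenvalue and the torsional rigidity, this has been confirmed by Goldman, Novaga and Ruffini \cite{GNR}; see also \cite{QFR}.

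\subsection{The higher order case}
For $s>1$, inequality \eqref{FK} itself is in question. The P\'olya-Szeg\H{o} principle and the maximum principle both fail, and extremals may change sign.

The global results we are aware of concern the clamped plate $s=2$. For $q=2$, \eqref{FK} is then Rayleigh's conjecture. It was proved by Nadirashvili \cite{Na} for $N=2$ and by Ashbaugh and Benguria \cite{AB} for $N=2,3$. The other dimensions are treated in the recent preprints \cite{Su,DSZ,R6}. Bucur and Laugesen \cite{BL} cover every $q$ in the plane. Ashbaugh, Bucur, Laugesen and Leylekian \cite{ABLL} showed that balls maximize the mean deflection under a uniform load, in every dimension.

We ask whether \eqref{FK} and its sharp quantitative form survive for an {\it arbitrary} order, integer or not, with no relation between $s$ and $N$.

\subsection{Main result}
The answer is positive for an interval of exponents $q$.

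\begin{teo}\label{teo:main}
Let $N\ge 2$ and $s>1$. There exist computable constants $q_0=q_0(N,s)>1$ and $\sigma=\sigma(N,s)>0$ with the following property. For every $1\le q\le q_0$ and every open set $\Omega\subset\R^N$ with $0<|\Omega|<+\infty$,
\[
|\Omega|^{\frac2q-1+\frac{2s}N}\,\lambda_{s,q}(\Omega)-|B|^{\frac2q-1+\frac{2s}N}\,\lambda_{s,q}(B)\ge \sigma\,\mathcal{A}(\Omega)^2 .
\]
In particular \eqref{FK} holds, and equality forces $\Omega$ to be a ball up to a null set.
\end{teo}

All polyharmonic operators are included. Nothing is assumed about the regularity or the topology of $\Omega$, nor about the sign of its extremals.

\begin{oss}[The range of $q$]
We expect \eqref{FK} to hold for every subcritical $q$, and Theorem \ref{teo:main} falls short of this. Our argument needs $q_0-1$ to be small, so it does not decide the case $q=2$. No smallness is required of $\mathcal{A}(\Omega)$.
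\end{oss}

\begin{oss}[Sharpness]
The power $2$ cannot be lowered. Let $U$ be the radial extremal of the unit ball $B$ found below, and let $M=\mathrm{diag}(1+\varepsilon,(1+\varepsilon)^{-1},1,\dots,1)$. The function $U\circ M^{-1}$ has the same $L^q$ norm as $U$, and
\[
[U\circ M^{-1}]_s^2=[U]_s^2\,\fint_{\mathbb{S}^{N-1}}|M^{-1}\theta|^{2s}\,d\theta=[U]_s^2\,\big(1+O(\varepsilon^2)\big).
\]
Hence the ellipsoid $MB$ has deficit $O(\varepsilon^2)$, while its asymmetry is of order $\varepsilon$.
\end{oss}

\subsection{Strategy of the proof}
The energy $[u]_s^2$ is an average of the one-dimensional energies of the restrictions of $u$ to lines. Averaging over directions is a classical route to Hardy inequalities, see Davies \cite{Da} and, for $s<1$, Loss and Sloane \cite{LS}. We prove a Hardy inequality of order $s$ on finite unions of intervals and deduce from it that
\begin{equation}\label{hardyintro}
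[u]_s^2\ge c_{N,s}\int_\Omega \frac{u^2}{w_\Omega^s}\,dx .
\end{equation}
Here $-\log w_\Omega$ is the potential which appears in the logarithmic Laplacian of Chen and Weth \cite{CW}. On the unit ball $w_B=1-|x|^2$, and \eqref{hardyintro} is an equality for $W=w_B^s$. Since $\log w_\Omega$ is a renormalized convolution of $1_\Omega$ with a decreasing kernel, Riesz's inequality applies to it. This settles the case $q=1$.

For $q>1$, the extremal $U$ of the ball is not explicit and \eqref{hardyintro} is strict at $U$. A direct use of \eqref{hardyintro} therefore loses an amount which does not vanish when $\Omega$ is a ball. To avoid this loss, on each line we transplant $U-W$ to the longest component of the section of $\Omega$, and we subtract it from $u$ {\it before} applying Hardy's inequality. The errors of first order cancel after integration over all lines, because $|\Omega|=|B|$. We show that the remaining errors are at most $C\,(q-1)$ times the deficit in the argument for $q=1$, so that they can be absorbed. For the Laplacian, estimates which are linear in a Faber-Krahn deficit were obtained in \cite{AKN} through free boundary regularity. No regularity theory is needed here.

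\subsection{Plan of the paper}
Section \ref{sec:2} collects some one-dimensional facts. Section \ref{sec:3} contains the Hardy inequality and the rearrangement of its weight. The estimates which allow us to take $q>1$ are in Section \ref{sec:4}, and Theorem \ref{teo:main} is proved in Section \ref{sec:5}. The function $U$ is constructed in Appendix \ref{sec:A}.

\section{Preliminaries}\label{sec:2}

From now on $s>1$, $B$ is the unit ball centered at the origin, and $W=(1-|x|^2)_+^s$. The constants $c,C>0$, and those implied by $\lesssim$ and $O(\cdot)$, depend only on $N$ and $s$.

\subsection{Restriction to lines}
For functions on $\R$ we set
\[
\e(v)=\|v\|^2=\frac{[v]_s^2}{\Gamma(2s+1)},\qquad A=\frac{1}{\Gamma(2s+1)}\left(-\frac{d^2}{dy^2}\right)^s,
\]
and we write $\e(\cdot,\cdot)$ for the corresponding scalar product. If $v_1,v_2$ have disjoint compact supports, the formula for the Fourier transform of $|\xi|^{2s}$ gives
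\begin{equation}\label{offdiag}
\e(v_1,v_2)=-\frac{\sin(\pi s)}{\pi}\iint\frac{v_1(y)\,v_2(y')}{|y-y'|^{1+2s}}\,dy\,dy'.
\end{equation}
On the set of lines $\ell\subset\R^N$ we use the measure
\[
\int F(\ell)\,d\ell=\fint_{\mathbb{S}^{N-1}}\int_{\theta^\perp}F(z+\R\,\theta)\,dz\,d\theta,\qquad\mbox{for which}\quad \int\Big(\int_\ell\varphi\Big)\,d\ell=\int_{\R^N}\varphi\,dx .
\]
By Plancherel's identity,
\begin{equation}\label{slicing}
\E(u):=\int\e(u|_\ell)\,d\ell=\left(\frac{1}{\Gamma(2s+1)}\fint_{\mathbb{S}^{N-1}}|\theta_1|^{2s}\,d\theta\right)[u]_s^2 ,
\end{equation}
so we may work with $\E$ in place of $[\,\cdot\,]_s^2$.

We call $S\subset\R$ {\it simple} if it is a finite union of bounded open intervals with disjoint closures. We call $\Omega\subset\R^N$ {\it polyhedral} if it is the interior of a finite union of closed cubes of a grid. Almost every line meets a polyhedral set in a simple set.

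\subsection{Intervals}
For $J=(\alpha,\beta)$, let $p_J$ be the polynomial $(y-\alpha)(\beta-y)$. The power $p_J^s$ is always extended by zero outside $J$. We set
\[
\tau(|J|)=\int_Jp_J^s\,dy=\tau(1)\,|J|^{2s+1}.
\]
The Green operator $G_J:L^2(J)\to\D(J)$ is defined by $\e(G_Jh,\varphi)=\int_J h\,\varphi$ for all $\varphi\in\D(J)$.

\begin{lm}\label{lm:interval}
For every bounded open interval $J$:
\begin{itemize}
\item[(i)] $G_J$ has a positive symmetric kernel, and $G_J1=p_J^s$;
\item[(ii)] if $v\in\D(J)$ and $\int_J v=0$, then $\e(v)\ge(2s+1)\int_Jv^2\,p_J^{-s}$;
\item[(iii)] for $y\in J$ and $y'\notin\overline J$,
\[
G_J\big(|\cdot-y'|^{-1-2s}\big)(y)=\frac{p_J(y)^s}{|p_J(y')|^s\,|y-y'|}.
\]
\end{itemize}
\end{lm}
\begin{proof}
Positivity follows from Boggio's formula, which holds for every $s>0$, see \cite{AJS}. Take $J=(-1,1)$ and let $C_n$ be the orthogonal polynomials for the weight $p_J^s$. By \cite{DKK},
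\begin{equation}\label{gegenbauer}
A\,(p_J^s\,C_n)=\binom{2s+n}{n}\,C_n\qquad\mbox{in }J .
\end{equation}
Thus the functions $p_J^s\,C_n$ form an orthogonal basis of $\D(J)$. They are also orthogonal in $L^2(J;p_J^{-s})$. This gives (i) and (ii).

Point (iii) follows from the invariance of $\e$ under the Kelvin transform $v\mapsto v^\star$, where $v^\star(x)=|x|^{2s-1}\,v(y'+1/x)$. Indeed $\int v^\star\,dx=\int v\,|y-y'|^{-1-2s}\,dy$, and the right-hand side of (iii) is transformed into $p_{J^\star}^s=G_{J^\star}1$, where $J^\star$ is the inverted interval.
\end{proof}

We fix a non-integer exponent $\mu$ such that $\max\{s/2,\,s-1\}<\mu<s-1/2$.

\begin{lm}\label{lm:morrey}
Let $S$ be simple, $y_0\notin S$ and $r>0$. If $|(y_0-r,y_0+r)\setminus S|\ge r/2$, then every $v\in\D(S)$ satisfies
\[
|v(y)|\lesssim r^{s-\frac12-\mu}\,|y-y_0|^\mu\,\|v\|,\qquad\mbox{for }|y-y_0|\le r .
\]
\end{lm}
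\begin{proof}
We may suppose that $v\in C_0^\infty(S)$, $y_0=0$ and $r=1$. The part of $v$ with frequencies $|\xi|>1$ has $C^\mu$ norm $\lesssim\|v\|$. For the remaining part, the derivative of order $k=\lceil s\rceil$ is bounded by $C\|v\|$. Hence $\|v-R\|_{C^\mu([-1,1])}\lesssim\|v\|$ for some polynomial $R$ of degree less than $k$. In particular $|R|\lesssim\|v\|$ on a set of measure at least $1/2$, and then on $[-1,1]$ by Remez's inequality. Thus $\|v\|_{C^\mu([-1,1])}\lesssim\|v\|$. Since $v$ vanishes near $0$, the claim follows.
\end{proof}

\section{A Hardy inequality of arbitrary order}\label{sec:3}

For a bounded open set $\Omega\subset\R^n$, $n\ge1$, we define $w_\Omega$ in $\Omega$ by
\[
\log w_\Omega(x)=\lim_{r\searrow0}\left(2\log r+c_n\int_{\Omega\setminus B_r(x)}\frac{dz}{|x-z|^n}\right),\qquad c_n=\frac{2}{|\mathbb{S}^{n-1}|}.
\]
In polar coordinates this reads
\begin{equation}\label{geomean}
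\log w_\Omega(x)=\fint_{\mathbb{S}^{n-1}}\log w_{\Omega\cap(x+\R\theta)}(x)\,d\theta .
\end{equation}
If $S\subset\R$ is simple and $y$ belongs to its component $J$, then
\begin{equation}\label{w1}
w_S(y)=p_J(y)\,\exp\left(\int_{S\setminus J}\frac{dy'}{|y-y'|}\right)\le|S\cap(-\infty,y)|\;|S\cap(y,+\infty)| .
\end{equation}
The inequality is obtained by sliding the other components towards $J$. From \eqref{geomean} and the intersecting chords theorem, we get $w_B=1-|x|^2$.

\subsection{The one-dimensional inequality}
When $s$ is not an integer, the components of $S$ interact through \eqref{offdiag}. We dominate this interaction by means of the torsion function of order $1/2$, which we construct from the classical conformal map onto a comb domain.

\begin{lm}\label{lm:comb}
Let $S$ be simple. There is a bounded continuous function $\chi>0$ on $S$ such that, for every component $J$ and every $y\in J$,
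\begin{equation}\label{chi}
\frac{\chi(y)}{\sqrt{p_J(y)}}=1+\frac1\pi\int_{S\setminus J}\frac{\chi(y')}{\sqrt{|p_J(y')|}}\,\frac{dy'}{|y-y'|},\qquad p_J(y)\le\chi(y)^2\le w_S(y).
\end{equation}
\end{lm}
\begin{proof}
Let $J_j=(\alpha_j,\beta_j)$, $j=1,\dots,d$, be the components. A real polynomial $R$ such that
\[
\int_{J_j}R\,\prod_{k=1}^d|p_{J_k}|^{-\frac12}\,dy=0,\qquad j=1,\dots,d,
\]
has a zero in each $J_j$. So this linear system has no nontrivial solution of degree less than $d$. Consequently it has a monic solution of degree $d$, with zeros $z_j\in J_j$. On $\mathbb{C}\setminus\overline S$ we set
\[
\Theta'(z)=\prod_{j=1}^d\frac{z-z_j}{\sqrt{(z-\alpha_j)(z-\beta_j)}},
\]
where each root behaves like $z$ at infinity. All periods vanish, so there is a primitive $\Theta(z)=z+O(1)$ which is real on $\R\setminus S$. We take boundary values from the upper half-plane. Then $\Theta'>0$ on $\R\setminus\overline S$, while on $J_j$ the derivative is a positive multiple of $i\,(z_j-y)$. Hence $\chi:=\mathrm{Im}\,\Theta$ is positive on $S$. Moreover $\mathrm{Re}\,\Theta$ is constant on each component and increasing in between.

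Fix $J=(\alpha,\beta)$ and add a real constant to $\Theta$, so that $\mathrm{Re}\,\Theta=0$ on $J$. The function
\[
\Phi(z)=\frac{\Theta(z)}{\sqrt{(z-\alpha)(z-\beta)}}=1+O(1/z)
\]
is continuous on the closed upper half-plane. Its real part is positive on $\R$, thus $|\arg\Phi|<\pi/2$ everywhere. On $\R$, its imaginary part vanishes outside $S\setminus J$. On $S\setminus J$ it equals $\pm\chi/\sqrt{|p_J|}$, with the plus sign to the right of $J$. We now use Cauchy's formula
\[
F(z)=\frac1\pi\int_\R\frac{\mathrm{Im}\,F(y')}{y'-z}\,dy'
\]
at $z=y\in J$, where $\Phi=\chi/\sqrt{p_J}$. The choice $F=\Phi-1$ gives the identity in \eqref{chi}, and with it the lower bound. The choice $F=\log\Phi$ gives the upper bound.
\end{proof}

Let $p$ be the function which equals $p_J$ on each component $J$ of $S$. We define
\[
P=\chi\,p^{s-\frac12}\ \mbox{ on }S,\qquad P=0\ \mbox{ on }\R\setminus S .
\]

\begin{prop}\label{prop:hardy}
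If $S$ is simple, then $p^s\le P\le w_S^{1/2}\,p^{s-1/2}\le w_S^s$ on $S$, and
\begin{equation}\label{hardy}
\e(v)\ge\int_S\frac{v^2}{P}\,dy,\qquad\mbox{for every }v\in\D(S).
\end{equation}
\end{prop}
\begin{proof}
The bounds on $P$ follow from \eqref{chi}. It is enough to prove \eqref{hardy} for $v\in C_0^\infty(S)$. Set $\psi=|J|^{1/2-s}\,P$ on each component $J$. Let $K$ be the operator whose kernel is $\pi^{-1}|y-y'|^{-1-2s}$ if $y,y'$ lie in different components, and zero otherwise. By \eqref{offdiag} and Young's inequality,
\begin{equation}\label{split}
\e(v)\ge\sum_J\e(v\,1_J)-\int_S|v|\,K|v|\ge\sum_J\e(v\,1_J)-\int_S\frac{K\psi}{\psi}\,v^2 .
\end{equation}
Fix a component $J$. If $y'$ lies in another component $J'$, then
\[
\frac{p_{J'}(y')}{|J'|}\le\dist(y',J)\le\frac{|p_J(y')|}{|J|},\qquad\mbox{hence}\qquad\psi(y')\le\chi(y')\left(\frac{|p_J(y')|}{|J|}\right)^{s-\frac12}.
\]
By Lemma \ref{lm:interval} (iii) and \eqref{chi}, on $J$ we obtain
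\[
G_J(K\psi)\le|J|^{\frac12-s}\,p_J^s\left(\frac{\chi}{\sqrt{p_J}}-1\right)=\psi-|J|^{\frac12-s}\,G_J1 .
\]
In other words $G_Jf\le\psi$, where $f=|J|^{1/2-s}+K\psi$. Since the kernel of $G_J$ is positive, Schur's test gives $\int_J h\,G_Jh\le\int_J h^2\,\psi/f$. With $h=v\,f/\psi$, we get
\[
\e(v\,1_J)\ge2\int_Jh\,v-\int_Jh\,G_Jh\ge\int_J\frac f\psi\,v^2=\int_J\frac{v^2}{P}+\int_J\frac{K\psi}{\psi}\,v^2 .
\]
We conclude by inserting this in \eqref{split}.
\end{proof}

Inequality \eqref{hardyintro} follows from \eqref{hardy}, \eqref{slicing}, \eqref{geomean} and Jensen's inequality.

\subsection{Rearrangement of the weight}
When $|\Omega|=|B|$, we use the following variant of the asymmetry introduced in \cite{BDV}:
\[
\varrho=\int_{\Omega\Delta B}\min\big\{|1-|x|^2|,\,1\big\}\,dx .
\]
At least half of $\Omega\Delta B$ lies at distance $\gtrsim|\Omega\Delta B|$ from $\partial B$. Therefore
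\begin{equation}\label{rhoA}
\mathcal{A}(\Omega)^2\lesssim|\Omega\Delta B|^2\lesssim\varrho .
\end{equation}

\begin{prop}\label{prop:riesz}
Every simple set $S$ satisfies $\int_Sw_S^s\le\tau(|S|)$. If $\Omega\subset\R^N$ is open and bounded with $|\Omega|=|B|$, then $w_\Omega\le1$ and, after a suitable translation of $\Omega$,
\begin{equation}\label{riesz}
\int_BW\,dx-\int_\Omega w_\Omega^s\,dx\ge c\,\varrho .
\end{equation}
\end{prop}
\begin{proof}
Let $\Omega\subset\R^n$ and let $\Omega^*$ be the centered ball of the same measure. Let $E\subset\Omega$ be compact. For $r$ small, $\log w_\Omega$ coincides on $E$ with $1_\Omega*c_n\min\{|z|^{-n},r^{-n}\}$, up to an additive constant depending only on $n$ and $r$. The same holds for $\Omega^*$ on $E^*$. Riesz's rearrangement inequality \cite[Theorem 3.7]{LL} gives $\int_E\log w_\Omega\le\int_{E^*}\log w_{\Omega^*}$. By letting $E$ exhaust $\{\log w_\Omega>t\}$, we get
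\[
\delta(t):=\int_{\Omega^*}(\log w_{\Omega^*}-t)_+-\int_\Omega(\log w_\Omega-t)_+\ge0,\qquad t\in\R .
\]
Moreover
\[
\int_{\Omega^*}w_{\Omega^*}^s-\int_\Omega w_\Omega^s=s^2\int_\R e^{st}\,\delta(t)\,dt .
\]
For $n=1$ this proves the first claim. If $\Omega^*=B$, then $\delta(0)\ge0$ gives $w_\Omega\le1$.

To prove \eqref{riesz}, fix a smooth radial kernel $k\le c_N|z|^{-N}$ whose radial derivative is negative for $z\ne0$, and which equals $c_N|z|^{-N}$ for $|z|\ge1/2$. There is a constant $c_0\in\R$ such that
\[
\log w_\Omega\le\phi_\Omega:=c_0+k*1_\Omega\qquad\mbox{in }\Omega,
\]
with equality at every $x$ such that $B_{1/2}(x)\subset\Omega$. In particular, the radially decreasing function $\phi_B$ equals $\log(1-|x|^2)$ on $B_{1/2}$. We translate $\Omega$ so that $\phi_\Omega$ is maximal at the origin, and we set
\[
h=\phi_\Omega-\phi_B=k*(1_\Omega-1_B).
\]
For $r\le1/4$, both $k$ and $\fint_{B_r}k(\cdot-x)\,dx$ are bounded, Lipschitz and radially decreasing, with radial derivative $\le-c$ near $\partial B$. As $1_\Omega-1_B$ has zero mean, we may subtract from these kernels their value on $\partial B$. This yields
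\[
-C\varrho\le h(0)\le-c\,\varrho,\qquad\int_{B_r}h\le-c\,\varrho\,r^N .
\]
Also $\nabla h(0)=0$, and $|h|+|D^2h|\lesssim\sqrt\varrho$ by \eqref{rhoA}. Thus $M_r:=\sup_{B_{2r}}|h|\lesssim\varrho+\sqr{\varrho}\,r^2$.

Let $r_0\le1/4$, $r\in[r_0/2,r_0]$ and $t=\log(1-r^2)$. If $\varrho$ is small in terms of $r_0$, then $\{\phi_\Omega>t\}\subset B_{2r}$, and
\[
\begin{split}
-\delta(t)&\le\int_{B_{2r}}\Big[(\phi_B+h-t)_+-(\phi_B-t)_+\Big]\le\int_{B_r}h+M_r\,\big|B_{2r}\cap\{|\phi_B-t|\le M_r\}\big|\\
&\le-c\,\varrho\,r^N+C\,M_r^2\,r^{N-2}\le-\varrho\,r^N\big(c-C\,r^2-C\,\varrho\,r^{-2}\big).
\end{split}
\]
We fix first $r_0$ and then $\varrho_0$ small enough. This proves \eqref{riesz} when $\varrho\le\varrho_0$.

If $\varrho>\varrho_0$, then $\log w_\Omega\le h(0)\le-c\,\varrho_0$. Hence $\delta(t)=\int_B(\log w_B-t)_+$ for $t\ge-c\,\varrho_0$, and the left-hand side of \eqref{riesz} is bounded below by a positive constant. Since $\varrho\le2|B|$, this is enough.
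\end{proof}

\section{Estimates on lines}\label{sec:4}

In this section $\Omega$ is polyhedral, $|\Omega|=|B|$, and \eqref{riesz} holds. We parametrize each line $\ell$ by arclength $y$, starting from its point closest to the origin. We use the following notation, omitting the dependence on $\ell$:
\begin{itemize}
\item $I=B\cap\ell=(-a,a)$, where $a=0$ if $\ell$ misses $B$;
\item $S=\Omega\cap\ell$ and $L=|S|$, while $P$ is the weight of Proposition \ref{prop:hardy} for $S$;
\item $J$ is a longest component of $S$, and $D=|S\setminus J|$;
\item $\varepsilon=|S\Delta I|+D$, so that $|J\Delta I|\le\varepsilon$.
\end{itemize}
We say that $\ell$ is {\it short} if $L\le4$, and {\it long} otherwise.

\subsection{Cancellation of first order terms}

\begin{lm}\label{lm:linear}
Suppose that $\gamma_\ell$ depends only on $\dist(\ell,0)$ and that $|\gamma_\ell|\le a^{2s}$. Then
\[
\left|\int\gamma_\ell\,(L-2a)\,d\ell\right|\lesssim\varrho .
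\]
\end{lm}
\begin{proof}
For a uniformly distributed line through a point $x$ with $|x|=r$, the distance $h$ from the origin has probability density $k_r(h)=C_N\,(h/r)^{N-2}\,(r^2-h^2)^{-1/2}\,1_{\{h<r\}}$. Thus the integral in the statement equals
\[
\int_{\R^N}(1_\Omega-1_B)\,\big(\overline\gamma(|x|)-\overline\gamma(1)\big)\,dx,\qquad\mbox{where }\ \overline\gamma(r)=\int_0^1\gamma(h)\,k_r(h)\,dh .
\]
We have $|\overline\gamma|\le1$ and $|\gamma(h)|\lesssim(1-h)^s$. Let $d=|r-1|\le1/4$. For $h\le1-2d$ we have $|k_r-k_1|\lesssim d\,(1-h)^{-3/2}$, while for $h>1-2d$ we have $|\gamma|\lesssim d^s$. Hence $|\overline\gamma(r)-\overline\gamma(1)|\lesssim\min\{|r-1|,1\}$.
\end{proof}

\subsection{A remainder term}
Let $\tu\ge0$ be a bounded function with compact support in $\Omega$. We define
\[
Q_\ell=\int_S\left(\frac{\tu^2}{P}-2\,\tu\right)dy+\tau(2a),\qquad\Q=\int Q_\ell\,d\ell .
\]
All errors in the proof will be compared with $\Q$. On a single line, they will be measured by
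\[
\Sigma_\ell=\int_S\frac{(\tu-P)^2}{P}\,dy,\qquad X_\ell=\varepsilon^2\,(a+\varepsilon)^{2s-1}+D\,L^{2s},
\]
and
\[
Y_\ell=\left\{\begin{array}{ll}
\Sigma_\ell+X_\ell,&\mbox{ if $\ell$ is short},\\[1ex]
\displaystyle L+\int_S\Big(\tu^2+\frac{\tu^2}{P}\Big)\,dy,&\mbox{ if $\ell$ is long}.
\end{array}\right.
\]
Notice that
\begin{equation}\label{QSigma}
Q_\ell=\Sigma_\ell-\int_SP+\tau(2a).
\end{equation}

\begin{prop}\label{prop:Q}
We have $\displaystyle\varrho+\int Y_\ell\,d\ell\lesssim\Q$.
\end{prop}
\begin{proof}
By the bound $P\le w_S^s$, formula \eqref{geomean} and Jensen's inequality, the average of $1/P(x)$ over the lines through $x\in\Omega$ is at least $w_\Omega(x)^{-s}$. Also $\int\tau(2a)\,d\ell=\int_BW$. Proposition \ref{prop:riesz} then gives
\begin{equation}\label{Qlow}
\Q\ge\int_\Omega\frac{(\tu-w_\Omega^s)^2}{w_\Omega^s}+\int_BW-\int_\Omega w_\Omega^s\ge\int_\Omega(\tu-1)_+^2+c\,\varrho .
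\end{equation}

Write $\varrho=\int\varrho_\ell\,d\ell$, where $\varrho_\ell=\int_{S\Delta I}\min\{|1-|x|^2|,1\}\,dy$, and put $\varepsilon_1=|S\Delta I|$. On $\ell$ we have $|1-|x|^2|\ge|a^2-y^2|$, and the set $\{|a^2-y^2|\le t\}$ has length $\lesssim t/(a+\sqrt t)$. The choice $t=c\,\varepsilon_1(a+\varepsilon_1)$ shows that
\begin{equation}\label{rhol}
\varrho_\ell\gtrsim\varepsilon_1\,\min\{\varepsilon_1\,(a+\varepsilon_1),\,1\}.
\end{equation}
On long lines $\varepsilon_1\ge L/2$, so $\varrho_\ell\gtrsim L$. Since $\tu+\tu^2\lesssim1+(\tu-1)_+^2$, from \eqref{Qlow} we infer
\begin{equation}\label{long}
\int_{\rm long}\Big(L+\int_S(\tu+\tu^2)\Big)\,d\ell\lesssim\Q .
\end{equation}

On short lines $a+\varepsilon_1\le7$, so \eqref{rhol} gives $\varepsilon_1^2\,(a+\varepsilon_1)^{2s-1}\lesssim\varrho_\ell$. By Taylor's formula,
\[
\tau(L)-\tau(2a)\le\tau'(2a)\,(L-2a)+C\varrho_\ell .
\]
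The term $\tau'(2a)(L-2a)$ is nonnegative on long lines. Therefore Lemma \ref{lm:linear} yields
\begin{equation}\label{short}
\int_{\rm short}\big(\tau(L)-\tau(2a)\big)\,d\ell\le C\varrho .
\end{equation}
Next, by H\"older's inequality and Propositions \ref{prop:hardy} and \ref{prop:riesz},
\begin{equation}\label{intP}
\int_SP\le\Big(\int_Sw_S^s\Big)^{\frac1{2s}}\Big(\int_Sp^s\Big)^{1-\frac1{2s}}\le\tau(L)\left(\frac{|J|}{L}\right)^{2s-1}\le\tau(L)-\tau(1)\,D\,L^{2s}.
\end{equation}
We use \eqref{QSigma} and \eqref{intP} on short lines, and the definition of $Q_\ell$ on long ones. This gives
\[
\int_{\rm short}\big(\Sigma_\ell+\tau(1)DL^{2s}\big)\,d\ell+\int_{\rm long}\int_S\frac{\tu^2}{P}\,d\ell\le\Q+\int_{\rm short}\big(\tau(L)-\tau(2a)\big)\,d\ell+2\int_{\rm long}\int_S\tu\,d\ell ,
\]
which is $\lesssim\Q$ by \eqref{Qlow}, \eqref{long} and \eqref{short}. Finally, $X_\ell\lesssim\varrho_\ell+DL^{2s}$ on short lines. Indeed $D\le L\le2a+\varepsilon_1$, so either $\varepsilon_1\ge a$ and $D\lesssim\varepsilon_1$, or $a\le L\le3a$.
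\end{proof}

The quantity $\Q$ also controls the distance between $\tu$ and $W$. We need this for the relative entropy
\[
H(t\,|\,t_0)=t\,\log\frac{t}{t_0}-t+t_0,\qquad t\ge0,\ t_0>0 .
\]

\begin{lm}\label{lm:entropy}
We have $\displaystyle\int_BH(\tu\,|\,W)\,dx+\int_{\R^N}(\tu-W)^2\,dx\lesssim\Q$.
\end{lm}
\begin{proof}
By Proposition \ref{prop:Q}, it suffices to bound the corresponding integrals on $\ell$ by $CY_\ell$. For long lines this follows from $H(\tu\,|\,W)\lesssim1+\tu^2+\log^2W$, since $\int_I\log^2W\,dy\lesssim1$.

Let $\ell$ be short and put $b=\varepsilon\,(a+\varepsilon)$. Using $P\ge p_J^s$ and $|J\Delta I|\le\varepsilon$ from below, and \eqref{w1} from above, we get
\[
(p_I-2b)_+^s\le P\le(p_I+2b)^s\ \mbox{ on }I,\qquad P\le(2b)^s\ \mbox{ on }S\setminus I .
\]
On $I\cap S$ we have
\[
H(\tu\,|\,W)=H(\tu\,|\,P)+(\tu-P)\log\frac PW+H(P\,|\,W)\le2\,\frac{(\tu-P)^2}{P}+\Xi ,
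\]
where $\Xi=P\log^2(P/W)+H(P\,|\,W)$. On $I\setminus S$ we have $H(\tu\,|\,W)=\Xi=W$.

The region $\{p_I\ge4b\}\subset I$ is empty unless $\varepsilon\le a$, and there $\Xi\lesssim b^2\,p_I^{s-2}$. As $s>1$, this region contributes $\lesssim\varepsilon^2a^{2s-1}$. On the rest of $I$ we have $\Xi\lesssim b^s\,(1+\log^2(4b/p_I))$, and the contribution is $\lesssim b^s\varepsilon\le\varepsilon^2(a+\varepsilon)^{2s-1}$. Thus $\int_I\Xi\lesssim X_\ell$.

The same splitting, together with $|S\setminus I|\le\varepsilon$, gives $\int_\ell(P-W)^2\lesssim X_\ell$. Since $P\lesssim1$, we also have $\int_\ell(\tu-P)^2\lesssim\Sigma_\ell$.
\end{proof}

\subsection{Comparison with the ball}
We set
\[
\kappa=q-1\ge0
\]
and assume from now on that $\kappa$ is small in terms of $N$ and $s$. The next result is proved in Appendix \ref{sec:A}.

\begin{prop}\label{prop:U}
There is a radial function $U=(1+\zeta)\,W\in\D(B)$, with $|\zeta|+|\nabla\zeta|\lesssim\kappa$ on $\R^N$, such that
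\begin{equation}\label{eqU}
\E(U,\varphi)=\int_BU^\kappa\,\varphi\,dx,\qquad\mbox{for every }\varphi\in\D(B).
\end{equation}
On each line meeting $B$, the restriction of $U-W$ equals $G_Ig_\ell$. The function $g_\ell$ is even, depends only on $a$, and
\begin{equation}\label{gl}
|g_\ell(y)|\lesssim\kappa\left(1-\frac{y^2}{a^2}\right)^{-\vartheta},\qquad\big|(U|_\ell)''(y)\big|\lesssim a^{2s-2}\left(1-\frac{y^2}{a^2}\right)^{s-2},\qquad y\in I,
\end{equation}
for a fixed exponent $0<\vartheta<\min\{s-1,1/2\}$. Moreover
\begin{equation}\label{average}
\fint_{\mathbb{S}^{N-1}}g_{x+\R\theta}(x)\,d\theta=U(x)^\kappa-1,\qquad\mbox{for a.\,e. }x\in B .
\end{equation}
\end{prop}

We extend $g_\ell$ by zero outside $I$. The following estimate is the main step. Its error term vanishes when $S=I$ and $|u|=U$.

\begin{prop}\label{prop:line}
Let $u\in C_0^\infty(\Omega)$ and $\tu=|u|/(1+\zeta)$. For almost every line, the restriction $v=u|_\ell$ satisfies
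\begin{equation}\label{line}
F_\ell:=\e(v)-2\int_\ell(1+g_\ell)\,|v|\,dy+\e(U|_\ell)\ge Q_\ell+\gamma_\ell\,(L-2a)-C\,\kappa\,Y_\ell ,
\end{equation}
where $\gamma_\ell$ depends only on $a$ and $|\gamma_\ell|\lesssim\kappa\,a^{2s}$.
\end{prop}
\begin{proof}
We write $U$ and $g$ in place of $U|_\ell$ and $g_\ell$, and we distinguish two cases.

\vskip.2cm\noindent
{\bf Case $\varepsilon>a/4$.} Here any $\gamma_\ell$ of the stated size will do. By \eqref{gl} we have $\|g\|_{L^2}\lesssim\kappa\sqrt a$ and $|\e(U)-\tau(2a)|\lesssim\kappa\,a^{2s+1}$. From \eqref{hardy} and $|\zeta|\lesssim\kappa$, we obtain
\[
F_\ell\ge Q_\ell+\gamma_\ell\,(L-2a)-C\kappa\left(\int_S\frac{\tu^2}{P}+\int_S\tu+\sqrt a\,\|\tu\|_{L^2(S)}+a^{2s}\,(a+L)\right).
\]
If $\ell$ is long, the bracket is clearly $\lesssim Y_\ell$. If $\ell$ is short, then $a+L\lesssim\varepsilon$, $P\lesssim\varepsilon^{2s}$ and $\varepsilon^{2s+1}\le X_\ell$. Hence
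\[
\int_S\frac{\tu^2}{P}\le2\,\Sigma_\ell+2\int_SP\lesssim Y_\ell,\qquad\int_S\tu+\sqrt a\,\|\tu\|_{L^2(S)}\lesssim\left(\varepsilon^{2s+1}\int_S\frac{\tu^2}{P}\right)^\frac12\lesssim Y_\ell .
\]

\noindent
{\bf Case $\varepsilon\le a/4$.} If $a=0$ every term vanishes, so let $a>0$. The line is short. Under the rescaling $v\mapsto a^{-2s}v(a\,\cdot)$, all terms of \eqref{line} are divided by $a^{2s+1}$, and the bounds on $\zeta$, $g$, $U$ are preserved. We may thus take $a=1$. Then
\[
J=(m-l,m+l),\qquad|m|+|l-1|\le\varepsilon\le\frac14,\qquad\varepsilon^2+D\lesssim X_\ell .
\]
Let $z_0=U-W$. We transplant $z_0$ and $g$ to $J$, by setting
\[
z(y)=l^{2s}\,z_0\Big(\frac{y-m}{l}\Big),\qquad\widetilde g(y)=g\Big(\frac{y-m}{l}\Big),\qquad Z=p_J^s+z .
\]
Then $z=G_J\widetilde g$, and
\begin{equation}\label{z}
|z|\lesssim\kappa\,p_J^s,\qquad|z-\zeta\,p_J^s|\lesssim\kappa\,\varepsilon\,p_J^s .
\end{equation}
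Inequality \eqref{line} is unchanged if $v$ is replaced by $-v$, so we suppose that $\e(v,p_J^s)\ge0$. We put
\[
\varphi=v-z,\qquad\omega=v-Z=\varphi-p_J^s,\qquad\mathfrak{d}=\e(\varphi)-2\int_S|\varphi|+\int_SP .
\]
By \eqref{hardy},
\begin{equation}\label{d}
\mathfrak{d}\ge\int_S\frac{(|\varphi|-P)^2}{P}.
\end{equation}

\noindent
{\it Step 1: the small components.} Let $\eta\in\D(S)$, and let $\psi\in\D(J)$ satisfy $|\psi|\le p_J^s$. We claim that
\begin{equation}\label{dust}
|\e(\psi,\eta\,1_{S\setminus J})|+\int_{S\setminus J}|\eta|\lesssim\sqrt D\,\|\eta\| .
\end{equation}
For the second term, this follows from \eqref{hardy} and $P\lesssim1$. By \eqref{offdiag}, the first term is $\lesssim\int_{S\setminus J}|\eta|\,d^{-s}$, where $d=\dist(\cdot,J)$. We apply Lemma \ref{lm:morrey} at the nearest endpoint of $J$, with $r=\max\{2D,d\}$. This gives
\[
|\eta|\,d^{-s}\lesssim\Big(D^{s-\frac12-\mu}\,d^{\mu-s}+D^{-\frac12}\Big)\,\|\eta\| .
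\]
Since $-1<\mu-s<0$, integration over a set of length $D$ proves \eqref{dust}.

\vskip.2cm\noindent
{\it Step 2: stability on the line.} We show that
\begin{equation}\label{omega}
\|\omega\|^2\lesssim\mathfrak{d}+D .
\end{equation}
Write $\varphi=\varphi_1+\eta$, where $\varphi_1\in\D(J)$ and $\eta$ is $\e$-orthogonal to $\D(J)$. The function $\psi=G_J(\mathrm{sign}\,\eta)$ satisfies $|\psi|\le p_J^s$, and
\[
0=\e(\psi,\eta)=\int_J|\eta|+\e(\psi,\eta\,1_{S\setminus J}).
\]
So $\int_S|\eta|\lesssim\sqrt D\,\|\eta\|$ by \eqref{dust}. It follows that
\begin{equation}\label{d1}
\mathfrak{d}\ge\mathfrak{d}_1+\frac12\,\|\eta\|^2-CD,\qquad\mbox{where }\ \mathfrak{d}_1=\e(\varphi_1)-2\int_J|\varphi_1|+\int_Jp_J^s .
\end{equation}
We further write $\varphi_1=t\,p_J^s+\varphi_2$, with $t\in\R$ and $\int_J\varphi_2=\e(p_J^s,\varphi_2)=0$. Then
\[
\mathfrak{d}_1=\e(\varphi_2)-\int_J\frac{\varphi_2^2}{p_J^s}+\int_J\frac{(|\varphi_1|-p_J^s)^2}{p_J^s}.
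\]
By Lemma \ref{lm:interval} (ii) we get $\|\varphi_2\|^2\lesssim\mathfrak{d}_1$, and then $(|t|-1)^2\lesssim\mathfrak{d}_1$. Our choice of sign gives
\[
t\,\tau(2l)=\e(\varphi,p_J^s)\ge-\int_Jz\ge-C\kappa .
\]
So $t\ge-1/2$, which implies $|t-1|\le3\,\big||t|-1\big|$. Since $\omega=(t-1)\,p_J^s+\varphi_2+\eta$, estimate \eqref{omega} follows from \eqref{d1}.

\vskip.2cm\noindent
{\it Step 3: absolute values.} Lemma \ref{lm:morrey} with $r=3$ gives $|\omega|\lesssim\dist(\cdot,\partial J)^\mu\,\|\omega\|$ on $I\cup J$. As $2\mu>s$, in particular
\begin{equation}\label{point}
\omega^2\lesssim p_J^s\,\|\omega\|^2\qquad\mbox{on }J .
\end{equation}
Let $E=\{y\in J:\varphi<|z|\}$. By \eqref{z} we have $\omega\le-p_J^s/2$ on $E$, so $p_J^s\lesssim\|\omega\|^2$ there. Hence
\begin{equation}\label{abs1}
\big||v|-|\varphi|-z\big|\le2\,|z|\,1_E\lesssim\kappa\,p_J^s\,1_E,\qquad\int_Ep_J^s\lesssim\|\omega\|^2 .
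\end{equation}
On $J$, the negative part of $v$ satisfies $v_-\le\omega^2/(4Z)\lesssim\|\omega\|^2$, by \eqref{point}. On $I\setminus J$, which has length at most $\varepsilon$, we have $|v|=|\omega|\lesssim\varepsilon^\mu\|\omega\|$. Since $\mu>1/2$, we obtain
\begin{equation}\label{abs2}
\left|\int g\,(|v|-v)\right|\lesssim\kappa\,\big(\|\omega\|^2+\varepsilon\,\|\omega\|\big).
\end{equation}

\noindent
{\it Step 4: expansion of the energy.} By \eqref{z} and \eqref{dust},
\[
\e(v)=\e(\varphi)+\e(z)+2\,\e(z,p_J^s+\omega)=\e(\varphi)+\e(z)+2\int z+2\int\widetilde g\,\omega+O\big(\kappa\sqrt D\,\|\omega\|\big).
\]
We have $\|\omega\|_{L^2}\lesssim\|\omega\|$ by \eqref{hardy}, and thus $\|\omega\|_{H^1(\R)}\lesssim\|\omega\|$. Consequently
\[
\left|\int(g-\widetilde g)\,\omega\right|=\left|\int_Ig(y)\,\big(\omega(y)-l\,\omega(m+l\,y)\big)\,dy\right|\lesssim\kappa\,\varepsilon\,\|\omega\| .
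\]
We combine these two estimates with \eqref{abs1}, \eqref{abs2} and \eqref{omega}, and arrive at
\begin{equation}\label{expansion}
F_\ell\ge\mathfrak{d}-\int_SP+\Psi(m,l)-C\kappa\,(\mathfrak{d}+X_\ell),
\end{equation}
where
\[
\Psi(m,l)=\e(z)-2\int g\,Z+\e(U)=l^{2s+1}\,\e(z_0)-2\,l^{2s}\int_Ig(y)\,U\Big(\frac{y-m}{l}\Big)\,dy+\e(U).
\]
We have $\Psi(0,1)=\e(U-z_0)=\tau(2)$. Since $g$ and $U$ are even, $\partial_m\Psi(0,1)=0$. Moreover $U\in C^1(\R)$, $\e(z_0)\lesssim\kappa^2$ and $\vartheta+(2-s)_+<1$. By \eqref{gl} and H\"older's inequality, the first and second derivatives of $\Psi$ are therefore $O(\kappa)$. We define $\gamma_\ell=\partial_l\Psi(0,1)/2$, which is to be multiplied by $a^{2s}$ in the original variables. Since $2l=L-D$, we get
\begin{equation}\label{Psi}
\Psi(m,l)=\tau(2)+\gamma_\ell\,(L-2)+O(\kappa\,X_\ell).
\end{equation}

\noindent
{\it Step 5: conclusion.} It remains to compare $\mathfrak{d}$ with $\Sigma_\ell$. We write
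\[
(1+\zeta)\,(\tu-P)=(|\varphi|-P)+(|v|-|\varphi|-z)+(z-\zeta\,p_J^s)-\zeta\,(P-p_J^s),
\]
and take norms in $L^2(S;P^{-1})$. The first three terms are estimated by \eqref{d}, \eqref{abs1} and \eqref{z}. For the last one we use $0\le P-p_J^s\le P$, together with $\int_S(P-p_J^s)\le\tau(L)-\tau(|J|)\lesssim D$, which follows from \eqref{intP}. This yields
\[
\sqrt{\Sigma_\ell}\le(1+C\kappa)\,\sqrt{\mathfrak{d}}+C\kappa\,\big(\|\omega\|+\varepsilon+\sqrt D\big).
\]
By \eqref{omega}, we conclude that $\Sigma_\ell\le(1+C\kappa)\,\mathfrak{d}+C\kappa\,X_\ell$. Together with \eqref{expansion}, \eqref{Psi} and \eqref{QSigma}, this proves \eqref{line}.
\end{proof}

\section{Proof of the main result}\label{sec:5}

\begin{proof}[Proof of Theorem \ref{teo:main}]
By scaling we assume $|\Omega|=|B|$. For $q=1+\kappa<2$, consider the translation invariant functional
\[
\mathcal{F}(u)=\E(u)-\frac2q\int_{\R^N}|u|^q\,dx .
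\]
We claim that, if $\kappa$ is small enough,
\begin{equation}\label{goal}
\mathcal{F}(u)\ge\mathcal{F}(U)+c\,\mathcal{A}(\Omega)^2,\qquad\mbox{for every }u\in C_0^\infty(\Omega).
\end{equation}
We can exhaust $\Omega$ by polyhedral sets containing the support of $u$, and restore their measure by dilations with ratios converging to $1$. Both sides of \eqref{goal} pass to the limit. It is thus enough to consider a polyhedral set, which we translate as in Proposition \ref{prop:riesz}.

Let $\tu=|u|/(1+\zeta)$. In $B$, Taylor's formula and the bound $r^{\kappa-1}\le r^{-1}+1$ give
\[
\frac{|u|^q}{q}-\frac{U^q}{q}-U^\kappa\,(|u|-U)=\kappa\int_U^{|u|}(|u|-r)\,r^{\kappa-1}\,dr\lesssim\kappa\,\Big(H(\tu\,|\,W)+(\tu-W)^2\Big).
\]
Outside $B$ we have $|u|^q/q\le|u|+\kappa\,u^2$. Also $\int_BU^q=\E(U)$ by \eqref{eqU}. Hence, by Lemma \ref{lm:entropy},
\[
\mathcal{F}(u)-\mathcal{F}(U)\ge\E(u)-2\int_{\R^N}|u|-2\int_B(U^\kappa-1)\,|u|+\E(U)-C\kappa\,\Q .
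\]
By \eqref{slicing} and \eqref{average}, the first four terms on the right add up to $\int F_\ell\,d\ell$. Proposition \ref{prop:line}, Lemma \ref{lm:linear} and Proposition \ref{prop:Q} now yield
\[
\mathcal{F}(u)-\mathcal{F}(U)\ge\Q-C\kappa\left(\varrho+\int Y_\ell\,d\ell+\Q\right)\ge(1-C\kappa)\,\Q .
\]
We choose $q_0\in(1,3/2)$ so that $C\,(q_0-1)\le1/2$ and all earlier smallness conditions on $\kappa$ hold. Then \eqref{goal} follows, because $\Q\gtrsim\varrho\gtrsim\mathcal{A}(\Omega)^2$.

Let $\Lambda(\Omega)$ be the multiple of $\lambda_{s,q}(\Omega)$ obtained by using $\E$ in place of $[\,\cdot\,]_s^2$. Minimizing over the multiples of a given function, we find
\[
\inf_{C_0^\infty(\Omega)}\mathcal{F}=-\frac{2-q}{q}\,\Lambda(\Omega)^{-\frac{q}{2-q}}.
\]
For $\Omega=B$, inequality \eqref{goal} shows that this infimum equals $\mathcal{F}(U)$. So $U$ is an extremal for the ball, and $\Lambda(B)=\E(U)/\|U\|_{L^q}^2\ge c$. By \eqref{goal} and the convexity of $t\mapsto t^{-q/(2-q)}$,
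\[
c\,\mathcal{A}(\Omega)^2\le\frac{2-q}{q}\Big(\Lambda(B)^{-\frac q{2-q}}-\Lambda(\Omega)^{-\frac q{2-q}}\Big)\le\Lambda(B)^{-\frac2{2-q}}\,\big(\Lambda(\Omega)-\Lambda(B)\big).
\]
This is the required estimate. Every constant comes from a direct inequality, so $q_0$ and $\sigma$ are computable.
\end{proof}

\appendix

\section{The extremal function of the ball}\label{sec:A}

Here we prove Proposition \ref{prop:U}. We regard radial functions on $B$ as functions of $r=|x|^2\in[0,1)$. Fix $0<\vartheta<\min\{s-1,1/2\}$ with $s-\vartheta\notin\mathbb{N}$, and an integer $M>2s+1$. Let $\mathcal{X}$ and $\mathcal{Z}$ be the Banach spaces of $C^M$ functions on $[0,1)$ with norms
\[
\|f\|_{\mathcal{X}}=\max_{k\le M}\,\sup_r\,(1-r)^{k+\vartheta}\,|f^{(k)}(r)|,\qquad\|\zeta\|_{\mathcal{Z}}=\max_{k\le M}\,\sup_r\frac{|\zeta^{(k)}(r)|}{1+(1-r)^{s-\vartheta-k}}.
\]
For $f\in\mathcal{X}$ we define
\[
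m_f(b)=\frac{\int_0^1(1-t)^{s-1}\,t^{\frac N2-1}\,f(b\,t)\,dt}{\int_0^1(1-t)^{s-1}\,t^{\frac N2-1}\,dt},\qquad\mathcal{K}f(r)=s\int_0^1t^{s-1}\,m_f\big(r+(1-r)\,t\big)\,dt .
\]
The next lemma is the radial form of Boggio's formula.

\begin{lm}\label{lm:K}
The operator $\mathcal{K}:\mathcal{X}\to\mathcal{Z}$ is bounded and $\mathcal{K}1=1$. For $f\in\mathcal{X}$, the function $V=W\,\mathcal{K}f$ belongs to $\D(B)$, and $\E(V,\varphi)=\int_Bf\,\varphi$ for every $\varphi\in\D(B)$.
\end{lm}
\begin{proof}
Since $1-b\,t\ge\max\{1-b,1-t\}$, we have
\[
|m_f^{(k)}(b)|\lesssim\|f\|_{\mathcal{X}}\int_0^1\frac{(1-t)^{s-1}}{(1-b\,t)^{k+\vartheta}}\,dt\lesssim\|f\|_{\mathcal{X}}\,\big(1+(1-b)^{s-\vartheta-k}\big).
\]
Differentiating $\mathcal{K}f$ under the integral sign $k$ times produces the factor $(1-t)^k$, so $\mathcal{K}f$ obeys the same bound. In particular $m=m_f$ is Lipschitz.

Let $W_b=(b-|x|^2)_+^s$ and $T(b)=\int W_b\,dx$. By Lemma \ref{lm:interval} (i) and \eqref{slicing}, we have $\E(W_b,W_{b'})=T(\min\{b,b'\})$. A change of variable and an integration by parts give
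\[
V=s\int_r^1(b-r)^{s-1}\,m(b)\,db=m(1)\,W_1-\int_0^1m'(b)\,W_b\,db .
\]
Hence $V\in\D(B)$ and $\E(V,W_b)=\int_0^bm\,T'$. By the definition of $m$, this equals $\int_Bf\,W_b\,dx$.

Every radial test function in $B$ has the form $\int_0^1\nu(b)\,W_b\,db$, where $\nu$ is a multiple of its Weyl derivative of order $s+1$ in the variable $r$. So the equation holds for radial test functions. By averaging over rotations, it holds for all of them.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:U}]
For $\|\zeta\|_{\mathcal{Z}}\le1/4$, we set
\[
f_\zeta=e^{\kappa\,h}-1,\qquad h=s\log(1-r)+\log(1+\zeta).
\]
We have $h\le1$, $|h|\lesssim(1-r)^{-\vartheta}$, and $|h^{(k)}|\lesssim(1-r)^{-k}$ for $1\le k\le M$. By the chain rule,
\[
\|f_\zeta\|_{\mathcal{X}}\lesssim\kappa,\qquad\|f_{\zeta_1}-f_{\zeta_2}\|_{\mathcal{X}}\lesssim\kappa\,\|\zeta_1-\zeta_2\|_{\mathcal{Z}} .
\]
For $\kappa$ small, $\zeta\mapsto\mathcal{K}f_\zeta$ is thus a contraction, and its fixed point satisfies $\|\zeta\|_{\mathcal{Z}}\lesssim\kappa$. We extend $\zeta$ by the constant $\zeta(1)$ outside $B$. As $s-\vartheta>1$, we have $|\zeta|+|\nabla\zeta|\lesssim\kappa$. By Lemma \ref{lm:K}, the function $U=(1+\zeta)\,W$ solves \eqref{eqU}.

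Let $n$ be the integer part of $s-\vartheta$. Taylor's formula at $r=1$ gives
\[
\zeta(1-t)=\sum_{j=0}^n\zeta_j\,t^j+R(t),\qquad|\zeta_j|\lesssim\kappa,\qquad|R^{(k)}(t)|\lesssim\kappa\,t^{s-\vartheta-k}\quad(k\le M).
\]
On a line with $I=(-a,a)$, we therefore have
\[
a^{-2s}\,(U-W)(a\,y)=\sum_{j=0}^n\zeta_j\,a^{2j}\,(1-y^2)_+^{s+j}+R_a(y).
\]
Here $R_a$ vanishes outside $(-1,1)$, and $|R_a^{(k)}(y)|\lesssim\kappa\,(1-|y|)^{2s-\vartheta-k}$ uniformly for $a\le1$. This proves the second bound in \eqref{gl}.

By \eqref{gegenbauer}, on $(-1,1)$ the operator $A$ maps the sum to a polynomial of size $O(\kappa)$. With a smooth partition of unity, we split $R_a$ into pieces $R_{a,i}$ supported where $1-|y|$ is comparable to $2^{-i}$. The series converges in $H^s(\R)$. By scaling and \eqref{offdiag},
\[
|A\,R_{a,i}(y)|\lesssim\kappa\,2^{i\vartheta}\,\big(1+2^i\,(1-|y|)\big)^{-1-2s},\qquad|y|<1 .
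\]
Summing over $i\ge0$ gives $|A\,R_a|\lesssim\kappa\,(1-|y|)^{-\vartheta}$. Thus $g_\ell=A\big((U-W)|_\ell\big)$, restricted to $I$, satisfies the first bound in \eqref{gl}.

Finally, for $\varphi\in C_0^\infty(B)$ we have
\[
\int\Big(\int_\ell g_\ell\,\varphi\Big)\,d\ell=\E(U-W,\varphi)=\int_B(U^\kappa-1)\,\varphi\,dx ,
\]
which is \eqref{average}.
\end{proof}

\end{document}
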